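\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\setlist[enumerate]{wide,label=(\roman*),font=\upshape}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}[subsection]{Theorem}
\newtheorem{lemm}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\numberwithin{equation}{subsection}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\Orth}{\mathsf O}

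\begin{document}
\title{Existence of sections in families of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
A compact complex threefold fibered over a curve in K3 surfaces of varying moduli has a holomorphic section as soon as it has a continuous section that avoids the critical points and has nonnegative anticanonical degree. The holomorphic sections satisfy Runge approximation and pass through as many prescribed points as the dimension count allows. No Kähler hypothesis is needed. In particular, every nontrivial smooth family of K3 surfaces over the projective line has a rationally connected total space, and every such family of degree two contains twistor lines.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
The twistor space of a Ricci-flat Kähler metric on a K3 surface is a family of K3 surfaces over $\PP^1$. It is foliated by holomorphic sections with normal bundle $\cO(1)^{\oplus2}$, the twistor lines, and the metric is recovered from these sections.

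Brecan, Kirschner, and Schwald \cite{BKS} proved that twistor spaces are unobstructed, and they proposed a moduli theory for families over $\PP^1$ in general. For K3 surfaces this theory was built by Greb and Schwald \cite{GS}. They show that every holomorphic map from a compact curve to the period domain comes from a family, so that twistor spaces form only a thin part of the moduli space. The geometric meaning of the other points is the subject of questions of Fels, Huckleberry, and Wolf \cite[p.~236]{FHW} and of Looijenga \cite[Question~3.1]{Loo}. Greb and Schwald answer these questions for small deformations of twistor spaces, where the twistor lines persist and Penrose's construction \cite{Pen} turns them into complex-hyperkähler metrics.

Beyond small deformations the first obstacle is the existence of a single section. Yau's theorem no longer provides one. The theorem of Graber, Harris, and Starr \cite{GHS} requires rationally connected fibers, whereas here most fibers may contain no curve at all. Nor can sections simply be carried along a path in the moduli space, because the total spaces are not Kähler and the area of a curve is not controlled by its homology class.

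\subsection{}
We show that sections exist nevertheless. A \emph{K3 fibration} is a holomorphic map $f\colon X\to C$ from a connected compact complex $3$-manifold onto a compact Riemann surface whose smooth fibers are K3 surfaces. It is \emph{non-isotrivial} when the period map of the smooth fibers is not constant. We write $X^\circ$ for the open set on which $f$ is a submersion.

\begin{theo}[Section theorem]\label{main}
Let $f\colon X\to C$ be a non-isotrivial K3 fibration, $K\subsetneq C$ a compact set, and $Z\subseteq K$ a set of $m\ge0$ points. Let $s_0\colon C\to X^\circ$ be a continuous section that is holomorphic near $K$ and satisfies
\[
-K_X\cdot s_0\ge 2m .
\]
Then there are holomorphic sections $s\colon C\to X$ that agree with $s_0$ on $Z$ and are arbitrarily close to $s_0$ uniformly on $K$.
\end{theo}

The set $K$ may be empty. The number $-K_X\cdot s_0-2m$ is the expected dimension of the space of sections of that degree through the $m$ points. Non-isotriviality cannot be dropped: the product of $\PP^1$ and a K3 surface without curves has only constant sections.

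The \emph{degree} of a smooth family $f\colon X\to\PP^1$ of K3 surfaces is $-\deg f_*\Omega^2_{X/\PP^1}$, as in \cite{BKS}. Twistor families have degree $2$.

\begin{coro}\label{twistor}
Let $f\colon X\to\PP^1$ be a nontrivial smooth family of K3 surfaces. Its degree is an even number $2k>0$, and the following hold.
\begin{enumerate}
\item Any $k+1$ points of $X$ in distinct fibers lie on a holomorphic section. In particular, $X$ is rationally connected.
\item The sections with normal bundle $\cO(k)^{\oplus2}$ cover a dense open subset of $X$.
\item When the degree is $2$, these sections form a nonempty complex $4$-manifold that carries a holomorphic Ricci-flat metric with holonomy in $\SL_2(\CC)$.
\end{enumerate}
\end{coro}

The section theorem also applies to projective threefolds.

\begin{coro}\label{CY}
Let $f\colon X\to C$ be a non-isotrivial K3 fibration with $c_1(X)=0$ in real cohomology, for instance on a Calabi--Yau threefold. Then $f$ has a holomorphic section if and only if every fiber has a component of multiplicity one. In this case every holomorphic section over a disc in $C$ is a locally uniform limit of global ones.
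\end{coro}

We do not claim that the complex $4$-manifold in Corollary~\ref{twistor} contains a compact real slice, as it does in the situation of \cite{GS}. Fibers of dimension greater than two are not treated.

\subsection{}
The closest algebraic result known to us is due to Hassett and Tschinkel \cite{HT}, who exhibit non-isotrivial pencils of K3 surfaces of geometric Picard rank one with Zariski dense sections. For rationally connected fibrations, approximation by global sections is proved by Du, Guo, and Xie \cite{DGX}. The recent work on the Oka property of K3 surfaces \cite{XZ,OA} concerns maps from Stein manifolds into a fixed surface. Like \cite{XZ}, we use Verbitsky's description of orbit closures in the period domain \cite{Ver}.

Our gluing scheme descends from Donaldson \cite{Don} and Gournay \cite{Gou}. They cancel the $\dbar$-error of a smooth map by many small poles and fill each pole with a rational curve. This requires rational curves that move freely. Those available to us are rigid $(-2)$-curves in special fibers. The residue of a pole filled by such a curve is not a free parameter, and the curves become arbitrarily complicated when many of them are used.

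\subsection{}
The new ingredient is the supply theorem, Theorem~\ref{supply}. It says that almost everywhere on the base, and at every point of the fiber, a disc of small radius $r$ supports fillable poles with residues of size nearly $r$ and in all directions. The proof rests on the following observation. The reflection in a $(-2)$-curve acts bimeromorphically on the Kuranishi family of a K3 surface, and away from the curve it is the identity on the central fiber. Long products of reflections can therefore magnify the base while hardly distorting the fibers. We use them to enlarge a small disc in $C$ to a disc of definite size near one particular Kummer surface, where the poles can be written down.

\subsection{Outline of the paper}
Section~\ref{conv} fixes the terminology. The corollaries are derived in Section~\ref{cor sec}. In Section~\ref{main sec} we state the supply theorem and deduce Theorem~\ref{main} from it. The remaining sections prove the supply theorem. Section~\ref{plug sec} contains two lemmas on poles, Section~\ref{kummer sec} constructs poles near the Kummer surface, and Section~\ref{supply sec} carries out the magnification.

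\section{Conventions, terminology, notation}\label{conv}

\subsection{}\label{k3 facts}
A \emph{family} $\cX\to T$ is a proper holomorphic submersion of complex manifolds whose fibers are K3 surfaces. We write $\Lambda$ for the K3 lattice and refer to \cite{Huy} for the basic theory. Two results are recorded for later use.
\begin{enumerate}
\item (Torelli.) Given a Hodge isometry $\gamma$ between the second cohomology lattices of two K3 surfaces, there is an isomorphism of the surfaces inducing $\pm\gamma w$, where $w$ is a product of reflections in $(-2)$-classes of type $(1,1)$.
\item (Verbitsky \cite[\S2.3]{Ver}.) If $\sigma$ is a period and the plane spanned by $\operatorname{Re}\sigma$ and $\operatorname{Im}\sigma$ contains no nonzero rational vector, then the $\Orth(\Lambda)$-orbit of $[\sigma]$ is dense in the period domain.
\end{enumerate}

\subsection{}
A \emph{frame} of a family $\cX\to T$ is a holomorphic map $F\colon D\times U\to\cX$, with $D\subseteq\CC$ and $U\subseteq\CC^2$ open, that lies over a holomorphic map $h\colon D\to T$ and has the property that each $F(t,\cdot)$ pulls back some holomorphic symplectic form of the fiber to $dy_1\wedge dy_2$. Fiber coordinates of this kind exist near every point of $\cX$. We call them \emph{symplectic}.

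The $1$-jets of divergence-free vector fields on the fibers form a complex vector bundle $J$ of rank $5$ on $\cX$. Symplectic coordinates identify its fibers with $\CC^2\oplus\mathfrak{sl}_2(\CC)$.

\subsection{}
Let $\Delta(t_0,r)\subset\CC$ denote the open disc with center $t_0$ and radius $r$. To this disc we attach the space $\cA$ of series $\sum_{k\in\ZZ}y_k((t-t_0)/r)^k$ with $y_k\in\CC^2$ and finite norm $\sum|y_k|$. It splits as $\cA^+\oplus\cA^-$, where $k\ge0$ in $\cA^+$ and $k<0$ in $\cA^-$. The projections are written $y\mapsto y^\pm$. Scalar series of this kind form a Banach algebra, so they can be substituted into convergent power series.

\begin{defi}
Let $F\colon D\times U\to\cX$ be a frame over $h$, and let $\Delta$ be a disc with closure in $D$. A \emph{plug} for $F$ on $\Delta$, at the point $y_0\in U$ and of \emph{width} $\varrho$, is a holomorphic map
\[
P\colon\{y\in\cA^+ : \|y-y_0\|<\varrho\}\to\cA^-
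\]
with the following properties.
\begin{enumerate}
\item We have $\sup\|P\|\le1$, and $U$ contains the ball of radius $\varrho+\sup\|P\|$ about $y_0$.
\item For every $y$, the map $t\mapsto F(t,y(t)+P(y)(t))$ on $\partial\Delta$ extends to a continuous lift $\overline\Delta\to\cX$ of $h$ that is holomorphic on $\Delta$.
\end{enumerate}
\end{defi}

The extension is allowed to leave the image of $F$, and it need not depend continuously on $y$.

\subsection{}\label{residue}
For $\Delta=\Delta(t_0,r)$ write $P(y)=\sum_{k\ge1}c_k(y)(t-t_0)^{-k}$. On the ball of radius $\varrho/2$ about $y_0$, Cauchy's estimates give
\begin{equation}\label{ck}
|c_k(y)|\le r^k,\qquad |c_1(y)-c_1(y')|=O(r\varrho^{-1}\|y-y'\|).
\end{equation}
The restriction $a$ of $c_1$ to constant functions is a holomorphic vector field near $y_0\in\CC^2$, the \emph{residue field} of $P$. It is divergence-free by Lemma~\ref{div} below. Its $1$-jet at $y_0$, an element of $\CC^2\oplus\mathfrak{sl}_2(\CC)$, is the \emph{jet} of $P$.

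A plug on $\Delta$ induces a plug on every larger disc $\Delta'$ with closure in $D$, concentric or not: restrict $y$ to $\Delta$, and use $F(t,y+P(y))$ on $\Delta'\setminus\Delta$. Neither the norm of $y$ nor that of $P(y)$ increases in this process, so the width and the residue field are unchanged.

\section{Smooth families and Calabi--Yau threefolds}\label{cor sec}

\subsection{Overview}\label{top}
In this section we assume Theorem~\ref{main}. Since K3 surfaces are simply connected, there is no obstruction to extending a continuous section of a K3 bundle over a real surface. Thus, if every fiber of a K3 fibration meets $X^\circ$, any sections given near finitely many disjoint closed discs, with values in $X^\circ$, extend from smaller neighborhoods to a continuous section $C\to X^\circ$.

\subsection{Proof of Corollary \ref{twistor}}
The degree $d$ of a nontrivial family is positive and equals the degree of its period map \cite[\S3]{BKS}, so $f$ is non-isotrivial. The real plane bundle underlying $f_*\Omega^2_{X/\PP^1}$ consists of positive planes in $\Lambda_\RR$. Orthogonal projection embeds it into the trivial bundle with fiber a fixed positive $3$-space. Its second Stiefel--Whitney class therefore vanishes, and $d=2k$.

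Every continuous section has anticanonical degree $d+2=2(k+1)$. Hence (i) follows from \ref{top} and Theorem~\ref{main}.

Fix distinct points $t_0,\dots,t_k\in\PP^1$. The holomorphic sections form a second-countable complex space, which is a countable union of complex manifolds. By (i) it surjects onto $X_{t_0}\times\dots\times X_{t_k}$. By Sard's theorem almost every point of this product comes from a section whose normal bundle $N$ has a surjective evaluation map $H^0(N)\to\bigoplus_jN_{t_j}$. Both summands of $N$ then have degree at least $k$. As $\deg N=2k$, we get $N\cong\cO(k)^{\oplus2}$. These sections cover a dense set, and this set is open because $N$ is globally generated with $H^1(N)=0$. This proves (ii).

For $k=1$ we have a fiberwise symplectic form with values in $f^*\cO(2)$ and sections with normal bundle $\cO(1)^{\oplus2}$. These are the data of Penrose's construction \cite{Pen}, see \cite[\S1.3]{GS}, which gives (iii).\qed

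\subsection{Proof of Corollary \ref{CY}}
A fiber meets $X^\circ$ exactly when it has a component of multiplicity one, and a holomorphic section lies in $X^\circ$. So the condition is necessary. If it holds, apply \ref{top} and Theorem~\ref{main} with $m=0$.\qed

\section{Proof of the section theorem}\label{main sec}

The following result is proved in Section~\ref{supply sec}.

\begin{theo}[Supply theorem]\label{supply}
Let $\cX\to T$ be a family with nonconstant period map over a connected Riemann surface, and let $0<\kappa<1$. There is an open set $T^*\subseteq T$, with complement of measure zero, that has the following property. Let $F\colon D\times U\to\cX$ be a frame over a coordinate chart $D$ of $T^*$, and let $(t_*,y_*)$ range over a compact subset of $D\times U$. Then for all sufficiently small $r$ and all $(t_*,y_*)$ there are finitely many plugs for $F$ on $\Delta(t_*,r)$, at $y_*$ and of width $r^\kappa$, such that the convex hull of their jets contains the ball of radius $r^{1+\kappa}$ about $0$.
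\end{theo}

\subsection{The equation}
Let the data of Theorem~\ref{main} be given. We may assume that $s_0$ is smooth. Put $\kappa=1/200$, and let $C^*$ be the set furnished by Theorem~\ref{supply} for the smooth part of $f$. After removing finitely many points from $C^*$, we have a meromorphic function $t$ on $C$ that is a local coordinate everywhere on $C^*$. The open set $C^*\setminus K$ is nonempty.

Let $N=s_0^*T_{X/C}$. If $g$ is the genus of $C$, our hypothesis says that $\deg N\ge2(g-1+m)$. By patching fiber coordinates with a partition of unity on $C$, we obtain a fiber-preserving diffeomorphism $\exp$ from a neighborhood of the zero section of $N$ onto a neighborhood of $s_0(C)$. It is holomorphic on the fibers, and its fiberwise derivative at zero is the identity. In holomorphic coordinates on $X$ it has the form $y=\phi(t,\xi)$. For a small section $\xi$ of $N$ we have
\begin{equation}\label{CR}
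\phi_\xi^{-1}\,\dbar\bigl(\phi(t,\xi(t))\bigr)=\dbar_N\xi+\eta+Q(\xi).
\end{equation}
The left side does not depend on the coordinates. On the right, $\dbar_N$ is a holomorphic structure on $N$, the form $\eta$ is $\dbar s_0$, and $Q(\xi)=O(|\xi|^2)$ involves no derivatives of $\xi$.

\begin{lemm}\label{inverse}
Let $\dbar'$ be a holomorphic structure on $N$ and $\Delta_0\subset C$ a disc. There is a trace-free $(0,1)$-form $\beta$ with values in $\operatorname{End}N$ and compact support in $\Delta_0$ such that $H^1(C,N(-Z))=0$ for the holomorphic structure $\dbar'-\beta$.
\end{lemm}
\begin{proof}
Take a general line bundle $M_1$ of degree $g-1+m$ and put $M_2=\det(N,\dbar')\otimes M_1^{-1}$. Then $H^1(M_j(-Z))=0$ for $j=1,2$. Off the center of $\Delta_0$ the bundles $N$ and $M_1\oplus M_2$ are holomorphically trivial, so they admit an isomorphism compatible with the identification of their determinants. As $\SL_2(\CC)$ is simply connected, we can alter it inside $\Delta_0$ to a smooth isomorphism over $C$ with the same determinant. Pull back the holomorphic structure of $M_1\oplus M_2$.
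\end{proof}

For such a structure, Hodge theory gives a right inverse $\cT_0$ of $\dbar'-\beta$. Its integral kernel is $O(\operatorname{dist}^{-1})$, with first derivatives $O(\operatorname{dist}^{-2})$. By subtracting a holomorphic section that has the same values on $Z$, chosen linearly, we get a right inverse $\cT$ whose values vanish on $Z$. It satisfies $\|\cT u\|_\infty=O(\|\cT_0u\|_\infty)$ and is bounded from $L^4$ to $W^{1,4}\subset C^{1/2}$.

\subsection{Preparations}\label{prep}
We first make $s_0$ holomorphic near the compact set $K'=K\cup(C\setminus C^*)$. Apply Lemma~\ref{inverse} to $\dbar_N$ and a disc $\Delta_0$ whose closure misses $K'$. Choose a cutoff function $\chi$ that is $1$ near $K'$ and $0$ on $\Delta_0$. Since $\eta$ vanishes near $K$ and $C\setminus C^*$ has measure zero, we can make $\|\chi\eta\|_{L^4}$ arbitrarily small. The contraction principle then gives a small solution of
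\[
\xi=-\cT\bigl(\chi(\eta+Q(\xi))\bigr).
\]
It is smooth and vanishes on $Z$, and $\exp\xi$ is holomorphic near $K'$. We replace $s_0$ by $\exp\xi$ and set up \eqref{CR} anew. Now $\eta$ has compact support in $C^*\setminus K$.

In the coordinate $\xi$ the bundle $s_0^*J$ becomes a subbundle of $N\oplus\operatorname{End}N$. It surjects onto $N$, and the kernel consists of the trace-free endomorphisms. Lift $\eta$ to a form $(\eta,\beta_0)$ with values in $s_0^*J$ and the same support, and apply Lemma~\ref{inverse} to $\dbar_N-\beta_0$. We obtain a form $(\eta,\beta)$ with values in $s_0^*J$ and compact support in $C^*\setminus K$ such that $\dbar_N-\beta$ has a right inverse $\cT$ as above. These data are fixed from now on.

\subsection{Choice of the plugs}
Let $r$ tend to zero, and put
\[
\ell=r^{1/4},\qquad \rho=r^{1/2+\kappa},\qquad R=\rho/3.
\]
We use only values of $r$ for which $\ell/\rho$ is an integer. Cover the support of $(\eta,\beta)$ by the squares of side $\ell$ that meet it, taken from a grid in the coordinate $t$. These \emph{large squares} lie in a fixed compact subset of $C^*\setminus K$. Divide them into squares of side $\rho$ with centers $t_i$, and put $\Delta_i=\Delta(t_i,R)$. Finitely many frames, each of them a chart of $X$, cover the relevant part of $s_0(C)$. To each large square we assign one that contains a neighborhood of fixed size of the corresponding part of $s_0(C)$.

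The jet $j_i^*=\pi^{-1}\rho^2(\eta,\beta)(t_i)$ has size $O(r^{1+2\kappa})$. By Theorem~\ref{supply} it lies in the convex hull of the jets of plugs on $\Delta(t_i,r)$, at $s_0(t_i)$ and of width $r^\kappa$. By \eqref{ck} these jets have size $O(r^{1-\kappa})$.

In each large square we go through the points $t_i$ in turn and select one plug $P_i$ at each. We choose its jet $j_i=(\alpha_i,A_i)$ so that $j_i-j_i^*$ has nonpositive real inner product with the sum of the previous differences. The squared norm of the total is then at most the sum of the squared norms. Hence, summing over a large square,
\begin{equation}\label{round}
\sum_i(j_i-j_i^*)=O(r^{1-\kappa}\ell/\rho)=O(\ell^2r^{1/4-2\kappa}).
\end{equation}

\subsection{The modified equation}\label{modified}
Let $\mathcal K$ be the set of sections $\xi$ of $N$ whose supremum norm and Hölder seminorm satisfy
\[
\|\xi\|_\infty\le r^{1/20},\qquad [\xi]_{C^{1/2}}\le r^{-1/40}.
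\]
It is convex, and compact in the uniform topology. Let $\xi\in\mathcal K$. On $\overline\Delta_i$ let $y=\phi(t,\xi)$ be the coordinate of $\exp\xi$ in the assigned frame, and let $y_i^+$ be the Cauchy integral of $y$ over $\partial\Delta_i$. The oscillation of $y$ on $\overline\Delta_i$ is $O(r^{9/40})$. So in the space $\cA^+$ of $\Delta(t_i,r)$ the function $y_i^+$ is within $O(r^{9/40})$ of each of the constants $y(t)$, $t\in\Delta_i$. In particular $P_i(y_i^+)=\sum c_k(t-t_i)^{-k}$ is defined. Put
\[
H_i=\sum_{k\ge1}c_kR^{-2k}\,\overline{(t-t_i)}^{\,k},
\]
which agrees with $P_i(y_i^+)$ on $\partial\Delta_i$. Define $\mathcal G(\xi)=\phi_\xi^{-1}\dbar H_i$ on $\Delta_i$, and $\mathcal G(\xi)=0$ outside these discs.

Suppose that $\xi\in\mathcal K\cap W^{1,4}$ solves
\begin{equation}\label{eq}
\dbar_N\xi+\eta+Q(\xi)=\mathcal G(\xi).
\end{equation}
Then $\exp\xi$ is holomorphic outside the closed discs. On $\Delta_i$ the function $y-H_i$ is holomorphic. It equals $y_i^+$, because the Cauchy integral of $H_i$ vanishes. Thus $y=y_i^++P_i(y_i^+)$ on $\partial\Delta_i$. Since $H_i=O(r/R)$, the function $y_i^+$ stays within $r^\kappa$ of the coordinate of $s_0(t_i)$. So $y_i^++P_i(y_i^+)$ defines a section on the annulus $r\le|t-t_i|\le R$, and the plug extends it over the inner disc.

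Doing this for all $i$ gives a continuous section that is holomorphic off finitely many circles, hence holomorphic. It equals $\exp\xi$ on $K$. It remains to solve \eqref{eq} with $\xi|_Z=0$.

\subsection{Conclusion}
Put $\cR(\xi)=\mathcal G(\xi)-\eta-\beta\xi-Q(\xi)$. We seek a fixed point of $\cT\circ\cR$ in $\mathcal K$.

Let $a_i$ be the residue field of $P_i$. By \eqref{ck}, on $\Delta_i$ we have
\[
R^2\,\dbar H_i=c_1+O(r^2/R)=a_i(y(t))+O(r^{1-\kappa+9/40}).
\]
The field $a_i$ is bounded by $r$ on a ball of radius $r^\kappa$, so its second derivatives are $O(r^{1-2\kappa})$. Taylor's formula and $r/R^2=9r^{-2\kappa}$ give
\[
\mathcal G(\xi)=O(r^{-2\kappa}),\qquad
\mathcal G(\xi)=R^{-2}(\alpha_i+A_i\xi)+O(r^{1/10-4\kappa})\quad\text{on }\Delta_i .
\]
The oscillation of $\xi$ on a large square is $O(\ell^{1/2}r^{-1/40})=O(r^{1/10})$, and $R^{-2}A_i=O(r^{-3\kappa})$. In integrating over a large square we may therefore replace $\xi$ by a constant and use \eqref{round}. It follows that the mean of $\cR(\xi)$ over each large square is $O(r^{1/10-4\kappa})=O(r^{2/25})$. Outside the large squares, $\cR(\xi)=-Q(\xi)=O(r^{1/10})$.

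Now estimate $\cT_0\cR(\xi)$ at a point. The large squares within distance $\ell$ of it contribute $O(\ell r^{-2\kappa})$. A large square at distance $d\ge\ell$ contributes
\[
O\bigl(\ell^2(r^{2/25}d^{-1}+r^{-2\kappa}\ell d^{-2})\bigr).
\]
Summing, we obtain
\[
\|\cT\cR(\xi)\|_\infty=O\bigl(r^{2/25}+r^{-2\kappa}\ell\,|\log\ell|\bigr)=O(r^{2/25}),\qquad
[\cT\cR(\xi)]_{C^{1/2}}=O(r^{-1/100}).
\]
For small $r$ the continuous map $\cT\circ\cR$ thus sends $\mathcal K$ to itself. By Schauder's theorem it has a fixed point. This point solves \eqref{eq}, vanishes on $Z$, and has supremum norm at most $r^{1/20}$. Theorem~\ref{main} follows.\qed

\section{Residue fields}\label{plug sec}

\begin{lemm}\label{div}
The residue field of a plug is divergence-free.
\end{lemm}
\begin{proof}
For a constant $z$ near $y_0$, let $s_z$ be the holomorphic lift provided by the plug. It extends to a fixed slightly larger closed disc, and on the additional annulus it is $F(t,z+P(z)(t))$.

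By the Arzelà--Ascoli theorem and the identity theorem, the set of $z$ with $\sup|ds_z|\le M$ is closed. By Baire's theorem one of these sets contains a ball, and on this ball $s_z$ depends continuously on $z$. The dependence is holomorphic for $t$ in the annulus. Holomorphic dependence propagates over the disc, because in local coordinates the Morera integrals with respect to $z$ are holomorphic in $t$.

Let $\omega_t$ be the symplectic form that $F(t,\cdot)$ pulls back to $dy_1\wedge dy_2$. The function $\omega_t(\partial_{z_1}s_z,\partial_{z_2}s_z)$ is holomorphic on the disc and equals $\det(1+D_zP)$ on the annulus. The latter function has residue $\operatorname{tr}Da(z)$. So $\operatorname{tr}Da$ vanishes on a ball, hence everywhere.
\end{proof}

The next lemma says that the residue field of a very small plug transforms nearly as a vector field, with only polynomial losses.

\begin{lemm}\label{change}
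There is an absolute constant $\nu\ge1$ with the following property. Let $0<\delta\le1/2$ and $0<e\le\delta^\nu$. Let $F'$ and $F(t,y)=F'(t,\theta(t,y))$ be frames, where $\theta$ is holomorphic for $|t-t_0|<2R$ and $|y-y_0|<\delta$. Put $y_0'=\theta(t_0,y_0)$, and assume that
\[
|\theta-y_0'|\le1,\qquad \|D_y\theta(t_0,y_0)^{-1}\|\le\delta^{-1}.
\]
Suppose that $F'$ has a plug on $\Delta(t_0,eR)$, at $y_0'$ and of width $\delta$, with residue field $a'$. Then $F$ has a plug on $\Delta(t_0,R)$, at $y_0$ and of width $\delta^\nu$, whose residue field $a$ satisfies
\[
|a-\theta(t_0,\cdot)^*a'|\le\delta^{-\nu}e^2R .
\]
\end{lemm}
\begin{proof}
Normalize so that $t_0=0$, $R=1$, and $y_0=y_0'=0$. We write $\widetilde O(u)$ for a term bounded by $\delta^{-c}u$, where $c$ is an absolute constant not depending on $\nu$.

By Cauchy's estimates and the inverse function theorem there is an absolute $c_1$ such that $\theta(t,\cdot)$ has a holomorphic local inverse $\vartheta(t,\cdot)$ on the ball of radius $\delta^{c_1}$ for $|t|<\delta^{c_1}$. Choose an absolute $c_2>c_1+1$ so large that, for the disc $\Delta(0,\delta^{c_2})$, the substitution $y\mapsto\theta(t,y)$ maps the ball of radius $\delta^{c_2}$ in $\cA^+$ into the ball of radius $\delta^{c_1}/10$. We work on this disc. By \eqref{ck} the given plug satisfies
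\[
P'(y')=a'(y'(0))/t+\widetilde O(e^2)=\widetilde O(e).
\]
Put $\Phi(y')=\vartheta(t,y'+P'(y'))$. Taylor's formula gives
\[
\Phi(y')^+=\vartheta(t,y')+\widetilde O(e),\qquad
\Phi(y')^-=D_y\vartheta(0,y'(0))\,a'(y'(0))/t+\widetilde O(e^2).
\]
Thus $y\mapsto\Phi(\theta(t,y))^+$ differs from the identity by $\widetilde O(e)$, and so does its derivative on a smaller ball. For $\nu$ large it has a holomorphic inverse $\iota=\mathrm{id}+\widetilde O(e)$ on the ball of radius $\delta^{c_2}/4$.

Put $y'=\theta(t,\iota(y))$ and $P(y)=\Phi(y')^-$. Then $y+P(y)=\Phi(y')$, whence
\[
F(t,y+P(y))=F'(t,y'+P'(y')).
\]
So $P$ is a plug, and its residue field is $\theta(0,\cdot)^*a'+\widetilde O(e^2)$. Finally enlarge the disc as in \ref{residue}.
\end{proof}

\section{Plugs near a Kummer surface}\label{kummer sec}

\subsection{}
Let $E=\CC/\ZZ[i]$, let $Y$ be the Kummer surface of $E\times E$, and let $G$ be the group of symplectic automorphisms of $Y$. Both $\SL_2(\ZZ[i])$ and the translations by $2$-torsion points act through $G$.

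Let $\cY\to B$ be the Kuranishi family of $Y$. We normalize nearby periods as $\sigma_Y+b+c\,\overline{\sigma_Y}$ with $b\in V\coloneqq H^{1,1}(Y)$. This identifies $B$ with a neighborhood of $0$ in $V$, and isometries of $\Lambda$ that fix $\sigma_Y$ act linearly on $b$. Fix a Hermitian norm $|\cdot|$ on $V$. A dot denotes the bilinear intersection form.

\subsection{Reflections}\label{refl}
Let $\Gamma\subset Y$ be a smooth rational curve. We recall the deformation theory of its contraction \cite{BW,BR}. After shrinking, $B$ is a double cover of the Kuranishi space of the nodal surface, and the covering involution is the reflection in $[\Gamma]$. Moreover, $\cY$ is a small resolution of the pulled back family. This has two consequences.

First, the reflection lifts to a bimeromorphic involution $s_\Gamma$ of $\cY$. It is biholomorphic outside the locus swept out by the deformations of $\Gamma$ over the hyperplane $[\Gamma]^\perp$. Off that locus it is the identity on all fibers over $[\Gamma]^\perp$.

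Second, near $\Gamma$ the family $\cY$ is glued from two charts $(b,w,p)$ and $(b,w',q)$ by
\begin{equation}\label{model}
w'=1/w,\qquad q=w(\varphi(b)-wp).
\end{equation}
Here $\varphi$ is a reduced equation of $[\Gamma]^\perp$, and $\Gamma=\{b=p=q=0\}$. The functions $p$, $q$, and $z=wp$ define the proper contraction onto $pq=z(\varphi-z)$. The model is $\SL_2(\CC)$-equivariant, so any point of $\Gamma$ can be taken as $w=\infty$.

A \emph{move} is a finite composition of involutions $s_\Gamma$ and elements of $G$, the latter acting on the germ of $\cY$ along $Y$. It is \emph{regular} on a set if each factor in turn is defined and biholomorphic near the successive images of that set. If a move $m$ is regular on the image of a frame $F$, then $m\circ F$ is a frame \emph{with the same plugs as $F$}. Indeed, a holomorphic disc that is not contained in the indeterminacy locus of a bimeromorphic map is transformed into a holomorphic disc.

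Orbit closures of large automorphism groups of surfaces are studied in general by Cantat and Dujardin \cite{CD}. For $Y$ there is a direct argument. The automorphism used in it is of the kind employed by Dinh and Oguiso \cite{DO}.

\begin{lemm}\label{minimal}
Every orbit of $G$ in $Y$ is dense.
\end{lemm}
\begin{proof}
We first show that an infinite closed $\SL_2(\ZZ[i])$-invariant subset of $E\times E$ is everything. We may assume that the first coordinates $z_1$ of its points take infinitely many values. The closure of $\ZZ[i]z_1$ is either $E$ or $\alpha^{-1}\ZZ[i]/\ZZ[i]$ for some $\alpha\ne0$, so these closures become arbitrarily dense in $E$. Applying the maps $(z_1,z_2)\mapsto(z_1,z_2+\beta z_1)$, we see that the subset contains some $\{z\}\times E$. The transposed maps then show that it contains $E\times\{z_2\}$ for every non-torsion point $z_2$. This proves the assertion.

The $2$-torsion points $e_1=0,e_2,e_3,e_4$ form a harmonic quadruple on $E/\pm$. Choose the labels and a coordinate so that they are $0,\infty,1,2$. Let $H_j$, $V_i$, and $E_{ij}$ be the curves of $Y$ over $E\times\{e_j\}$, $\{e_i\}\times E$, and $(e_i,e_j)$. The cycle
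\[
H_1+E_{11}+V_1+E_{12}+H_2+E_{22}+V_2+E_{21}
\]
is a fiber of type $\mathrm I_8$ of an elliptic fibration, and $E_{31}$ and $E_{41}$ are sections. The translation taking $E_{31}$ to $E_{41}$ lies in $G$. On $H_1\setminus\{0,\infty\}$ it is multiplication by $2$.

Let $\Sigma\subseteq Y$ be nonempty, closed, and $G$-invariant. If it contains the image of a non-torsion point, then $\Sigma=Y$ by the first paragraph. Otherwise $\Sigma$ meets $H_1$. Indeed, every torsion point can be moved into $E\times\{0\}$. A point of an exceptional curve can be translated into $E_{11}$, where its orbit under the upper triangular unipotent matrices has $E_{11}\cap H_1$ in its closure. After a translation we have a point of $\Sigma$ in $H_1\setminus\{0,\infty\}$. So $\Sigma\cap H_1$ is infinite, and again $\Sigma=Y$.
\end{proof}

\subsection{}\label{gamma}
Let $\Gamma_0,\Gamma_1,\Gamma_2\subset Y$ be the smooth rational curves coming from the graphs of multiplication by $0$, $3$, and $-5$ on $E$. Then $\Gamma_1\cdot\Gamma_2=(64-4)/2=30$. The sets $\Gamma_0\cap\Gamma_1$ and $\Gamma_0\cap\Gamma_2$ come from the points of order $3$ and $5$, so they are nonempty and disjoint.

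Put $\gamma=s_{\Gamma_1}s_{\Gamma_2}$. On the plane spanned by $[\Gamma_1]$ and $[\Gamma_2]$ it has irrational eigenvalues $\lambda>1$ and $\lambda^{-1}$. The corresponding eigenvectors $u_+$ and $u_-$ are isotropic, and we take them to be positive combinations of the two classes. Write
\[
b=b_+u_++b_-u_-+b_0,\qquad b_0\perp[\Gamma_1],[\Gamma_2].
\]
The linear form $b\mapsto b_+$ is a positive multiple of $b\mapsto u_-\cdot b$.

At a point of $Y\setminus\Gamma_j$ the differential of $s_{\Gamma_j}$ is a reflection of the tangent space of $\cY$. Let $\zeta_j$ be its $(-1)$-eigenvector lying over $[\Gamma_j]$. It depends holomorphically on the point. If $u_+=c_1[\Gamma_1]+c_2[\Gamma_2]$, then on $Y\setminus(\Gamma_1\cup\Gamma_2)$ the vector $\zeta=c_1\zeta_1+c_2\zeta_2$ is the unique $\lambda$-eigenvector of $D\gamma$ over $u_+$.

Use the model \eqref{model} for $\Gamma_0$, with $w=\infty$ outside $\Gamma_1\cup\Gamma_2$. Rescale $\varphi$, $p$, and $q$ so that $d\varphi(u_+)=1$ at $0$. Along $\Gamma_0\setminus\Gamma_j$ put $\psi_j(w)=dp(\zeta_j)$. The function $dq(\zeta_j)=w\,d\varphi([\Gamma_j])-w^2\psi_j$ is regular at $\infty$, so
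\[
\psi_j=d\varphi([\Gamma_j])/w+O(w^{-2}),\qquad d\varphi([\Gamma_j])\ne0 .
\]
By Liouville's theorem $\psi_j$ has a non-removable singularity in $\Gamma_0\cap\Gamma_j$. Hence $\psi=dp(\zeta)=c_1\psi_1+c_2\psi_2$ has at least two singularities. The nonzero solutions of $\psi'+\psi^2=0$ are the functions $1/(w-w_0)$, so our $\psi$ is not a solution.

We can therefore fix a point $x\in\Gamma_0$, the image of a torsion point, such that
\begin{equation}\label{riccati}
(\psi'+\psi^2)(x)\ne0 .
\end{equation}
We take $x$ outside $\Gamma_1$, $\Gamma_2$, the exceptional curves, and $\{w=\infty\}$. Fix symplectic coordinates $(b,y)$ on $\cY$ centered at $x$. Every holomorphic disc $h$ near $0\in B$ then has the \emph{product frame} $(t,y)\mapsto(h(t),y)$.

\begin{prop}\label{seed}
There are a neighborhood $U_0$ of $x$ in $Y$, a divergence-free holomorphic vector field $a$ near $\overline U_0$ with $a(x)=0$ and $Da(x)\ne0$, and constants $\rho_0,\varrho_0>0$ with the following property. Let $M\ge1$, let $k$ be a positive integer, let $|c|\ge1/M$, and put $r_k=\rho_0\lambda^{-k}/|c|$. Let $h\colon\Delta(t_0,2r_k)\to B$ be holomorphic with
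\[
h(t_0)_+=0,\qquad h'(t_0)_+=c,\qquad |h'|,|h''|\le M .
\]
If $|h(t_0)|+\lambda^{-k}$ is small enough in terms of $M$, then the product frame over $h$ has a plug of width $\varrho_0$ on $\Delta(t_0,r_k)$ at every point of $U_0$. Its residue field is $\lambda^{-k}(a+o(1))/c$, where $o(1)$ tends to zero in $C^1(U_0)$ with $|h(t_0)|+\lambda^{-k}$, uniformly for fixed $M$.
\end{prop}
\begin{proof}
There are three steps.

\subsubsection{The limit frame}
Near $x$ we have
\begin{equation}\label{gamma local}
\gamma(b,y)=\bigl(\gamma b,\;y+b_+\alpha_+(b,y)+b_-\alpha_-(b,y)\bigr)
\end{equation}
with holomorphic $\alpha_\pm$, because both involutions are the identity there when $b_+=b_-=0$. Consider $\Psi_k(\tau,y)=\gamma^k(\lambda^{-k}\tau u_+,y)$. The $j$th factor moves $y$ by $O(\lambda^{j-k}|\tau|)$ in the $C^1$-norm, and these bounds are summable. So for small $\rho_0$ and a small ball $U$, the maps $\Psi_k$ converge uniformly on $\Delta(0,2\rho_0)\times U$ to a frame $\Psi$. We have $\Psi(0,y)=(0,y)$ and $\gamma\Psi(\tau/\lambda,y)=\Psi(\tau,y)$. Hence $\partial_\tau\Psi(0,\cdot)=\zeta$.

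For $h$ as in the statement put $e=|h(t_0)|+\lambda^{-k}$ and
\[
F_k(\tau,y)=\gamma^k\bigl(h(t_0+\lambda^{-k}\tau/c),y\bigr).
\]
After $j$ factors the base point has coordinates
\[
b_+=\lambda^{j-k}(\tau+O(e)),\qquad b_-=O(\lambda^{-j}e),\qquad b_0=O(e).
\]
By \eqref{gamma local} the corresponding fiber maps of $F_k$ and $\Psi_k$ differ by $O((\lambda^{j-k}+\lambda^{-j})e)$. Consequently $F_k=\Psi+O(e)$, and $\gamma^k$ is regular on the points in question.

\subsubsection{Plugs for frames near $\Psi$}
Let $F$ be a frame uniformly close to $\Psi$. Let $\Xi_F(\tau,y)$ be its coordinates $(w,p)$, and let $\varphi_F(\tau)$ be the value of $\varphi$ along its base map. Given a small $y\in\cA^+$ for the disc $\Delta(0,\rho_0)$, we look for small $P\in\cA^-$ and $\mu,\tau_1\in\CC$ with
\begin{equation}\label{system}
\Xi_F(\tau,y+P)^-=\Bigl(\frac{\mu}{\tau-\tau_1},0\Bigr),\qquad
p(\tau_1)=0,\qquad \mu\,p'(\tau_1)=\varphi_F(\tau_1).
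\end{equation}
Here $(w_+,p)$ denotes $\Xi_F(\tau,y+P)^+$.

A solution gives the lift required of a plug. Indeed, put $w=w_++\mu/(\tau-\tau_1)$. By the last two equations $z=wp$ and $q=w(\varphi_F-z)$ are holomorphic. So $(w,p)$ is a holomorphic disc in the model \eqref{model}. The functions $p,q,z$ are small on the boundary circle when $\rho_0$ and $y$ are small. By the maximum principle the disc stays in the neighborhood of $\Gamma_0$ where the model is valid.

For $F=\Psi$ and $y=0$, the system has the solution $P=0$, $\mu=\tau_1=0$. We linearize there and denote variations by dots. The matrix $A(\tau)=D_y\Xi_\Psi(\tau,0)$ is holomorphic and invertible on the closed disc. So $\dot P\mapsto(A\dot P)^-$ is an automorphism of $\cA^-$, and the first equation gives
\[
\dot P=\dot\mu\,A(0)^{-1}\partial_w/\tau .
\]
Since $\partial_\tau\Psi(0,\cdot)=\zeta$, the $p$-component of $A'(0)A(0)^{-1}\partial_w$ is $\psi'(x)$, and the unperturbed function $p$ has $p'(0)=\psi(x)$. The other two equations therefore become
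\[
dp(\dot y(0))+\psi'(x)\dot\mu+\psi(x)\dot\tau_1=0,\qquad \psi(x)\dot\mu=\dot\tau_1 .
\]
By \eqref{riccati} the linearization in $(P,\mu,\tau_1)$ is invertible. The implicit function theorem yields a solution that is holomorphic in $y$ and continuous in $F$, for $\|y\|<2\varrho_0$ and $F$ near $\Psi$.

\subsubsection{Conclusion}
Let $a$ be the residue field for $F=\Psi$. Then $a(x)=0$, and the linearized equations give
\[
Da(x)=-\frac{dp\otimes\partial_w}{(\psi'+\psi^2)(x)}\ne0 .
\]
Take $U_0=\{|y|<\varrho_0\}$. The frames $F_k$ have plugs with residue fields $a+o(1)$. By \ref{refl} these are plugs for the product frame over $h$. Returning from $\tau$ to $t$ multiplies the residue field by $\lambda^{-k}/c$.
\end{proof}

Let $\mathcal N$ be the compact set of unit vectors in $V$ that are complex multiples of real isotropic vectors. We write $j_y$ for the $1$-jet at $y$.

\begin{prop}\label{span}
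There are a finite set $G_0\subset G$, a compact set $U_1\subset U_0$, and $c_0>0$ such that for all $y\in Y$ and $v\in\mathcal N$ the convex hull of
\[
\bigl\{\,j_y(g^*a)/(gv)_+ \;:\; g\in G_0,\ g(y)\in U_1,\ |(gv)_+|\ge c_0\,\bigr\}
\]
contains the ball of radius $c_0$ about $0$ in $J_y$.
\end{prop}
\begin{proof}
Having $0$ in the interior of the convex hull of finitely many vectors is an open condition. By compactness it suffices to fix $(y,v)$ and show that these jets lie in no closed real half-space through $0$, where now $g$ ranges over all elements with $g(y)\in U_0$ and $(gv)_+\ne0$. We may take $v$ real and in the closure of the positive cone. Then $(gv)_+\ge0$, with equality only when $gv\in\RR u_-$.

Equality occurs for only finitely many $g$. Indeed, an automorphism preserving the irrational line $\RR u_-$ preserves the rational plane spanned by $[\Gamma_1]$ and $[\Gamma_2]$. It preserves the nef cone in that plane, which is spanned by $15[\Gamma_1]+[\Gamma_2]$ and $[\Gamma_1]+15[\Gamma_2]$. So it fixes $[\Gamma_1]+[\Gamma_2]$, a class of positive square, and the stabilizer of such a class in $G$ is finite.

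Let $\Sigma$ be the set of pairs $(y,\omega)$, where $\omega$ is a nonzero real linear form on $J_y$ up to positive scaling, such that $\omega(j_y(g^*a))\le0$ for all $g$ with $g(y)\in U_0$. It is a closed $G$-invariant subset of a compact sphere bundle. If the proposition fails, some pair satisfies these inequalities with finitely many exceptions. Any accumulation point of its images under distinct elements of $G$ then lies in $\Sigma$. So it suffices to show that $\Sigma$ is empty.

We use the following fact. For a subgroup of finite index in $\SL_2(\ZZ[i])$, the orbit of a nonzero vector of $\CC^2$ or $\mathfrak{sl}_2(\CC)$ generates the whole space as a closed convex cone. To see this, note that the subgroup acts irreducibly and contains the upper triangular unipotent matrices $n_\alpha$ for $\alpha$ in a lattice of $\CC$. For a suitable vector $u$ of the orbit we have $n_\alpha u=\alpha^ku_0+O(|\alpha|^{k-1})$, with $u_0\ne0$ and $k=1$ or $2$. The cone therefore contains the complex line $\CC u_0$, and by irreducibility it contains everything.

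Suppose that $\Sigma\ne\emptyset$. By Lemma~\ref{minimal} it contains a pair $(x,\omega)$. A subgroup of finite index in $\SL_2(\ZZ[i])$ fixes $x$ and acts linearly in the flat coordinates of $E\times E$. Since $j_x(a)=(0,Da(x))$ is nonzero, the fact just proved shows that $\omega$ annihilates all jets with value zero.

The pairs with this last property form a nonempty closed invariant subset of $\Sigma$. By Lemma~\ref{minimal} again, there is such a pair over a point $x'\in U_0$ that comes from a torsion point of order greater than $2$ and satisfies $a(x')\ne0$. We obtain a nonzero real linear form on $T_{x'}Y$ that is nonpositive on the orbit of $a(x')$ under the stabilizer of $x'$. This contradicts the same fact.
\end{proof}

\section{Proof of the supply theorem}\label{supply sec}

\subsection{A right-angled polyhedron}\label{poly}
The surface $Y$ is a double cover of the blow-up of $(E/\pm)^2=\PP^1\times\PP^1$ in the sixteen points $(e_i,e_j)$. Choose a permutation of the four points $e_i$ that is not induced by a Möbius transformation. Blowing up only the four points of its graph gives a del Pezzo surface $S$ of degree $4$, together with a morphism $\pi\colon Y\to S$ of generic degree two.

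Let $l_1,\dots,l_{16}$ be the lines of $S$. Put $L=\pi^*\operatorname{Pic}S$ and $\delta_i=[\pi^*l_i]$. The lattice $L$ has signature $(1,5)$, and $\delta_i^2=-2$. For $i\ne j$ the product $\delta_i\cdot\delta_j$ is $2$ if the lines meet and $0$ otherwise. The curve $\pi^{-1}(l_i)$ is contractible, so its components span a negative definite root lattice, in which $\delta_i$ is a root. The reflection in $\delta_i$ is therefore a product of reflections in these components. We fix such a product. In this way every word in the sixteen reflections becomes a move. On $Y$ this move is regular, and equal to the identity, outside the preimages of the lines that occur in the word.

Let $\HH\subset L_\RR$ be the hyperbolic $5$-space of vectors of square $1$ in the positive cone. The polyhedron
\[
\Omega=\{p\in\HH : p\cdot\delta_i\ge0\text{ for all }i\}
\]
corresponds to the nef cone of $S$, so it has finite volume. Two facets that meet in $\HH$ are orthogonal and belong to disjoint lines. Hence $\Omega$ is a fundamental domain for the group $W$ generated by the sixteen reflections \cite{Vin}.

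Choose a locally finite $W$-invariant family of open horoballs at the cusps, with disjoint closures. Let $\Omega_0$ be the compact set obtained by removing them from $\Omega$. A connected set that accumulates at two different ideal points is not covered by the closed horoballs. It follows that in a totally geodesic subspace of dimension at least $2$, every ideal point is a limit of points of the subspace outside the closed horoballs.

\begin{defi}
Decompose vectors as $b=b_L+b^\perp$ according to $V=L_\CC\oplus L_\CC^\perp$. A pair $(b,v)\in V\times(V\setminus\{0\})$ is \emph{$\eps$-admissible} when
\begin{enumerate}
\item $|b^\perp|\le\eps$, $\ |b_L\cdot\overline{b_L}|\le\eps^2$, and $b\cdot p=0$ for some $p\in\Omega_0$;
\item $|v^\perp|\le\eps|v|$ and $|v\cdot v|+|v\cdot\bar v|\le\eps|v|^2$.
\end{enumerate}
\end{defi}

The form on $p^\perp$ is negative definite, uniformly for $p\in\Omega_0$. So (i) implies $b=O(\eps)$. By (ii) the distance from $v/|v|$ to $\mathcal N\cap L_\CC$ tends to zero with $\eps$, because orthogonal real isotropic vectors in a Lorentzian space are proportional.

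\begin{lemm}\label{rounds}
There is a finite set of words in the sixteen reflections with the following property for all small $\eps$. Let $(b,v)$ be $\eps$-admissible, and let $I$ be a possibly empty set of pairwise intersecting lines. Then one of the words, $w$, uses no line of $I$, makes $(wb,wv)$ $\eps$-admissible, and satisfies
\begin{equation}\label{expand}
|wv|\ge2|v|,\qquad |wv|^2\ge2\,\|w\|\,|v|^2 .
\end{equation}
\end{lemm}
\begin{proof}
Let $W_I$ be generated by the reflections not belonging to $I$, and let $\Theta=W_I\Omega$. This is a closed set. Every boundary point of $\Theta$ lies on a hyperplane contained in $\Theta$. Indeed, after a translation by $W_I$ the point lies in $\Omega$. It must lie on a facet belonging to $I$, since otherwise all adjacent copies of $\Omega$ are in $\Theta$. The facets meeting this one belong to lines disjoint from its line, so their reflections lie in $W_I$. Under these reflections the facet tiles its hyperplane.

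Suppose that the lemma fails. Then there are $\eps_n$-admissible pairs $(b_n,v_n)$, with $\eps_n\to0$ and $|v_n|=1$, for which no word of length at most $n$ works. Passing to a subsequence, we may assume that $I$ is fixed and that $v_n\to v\in\mathcal N\cap L_\CC$.

The subspace $\Pi_n=\HH\cap b_n^\perp$, cut out by the equation $b_n\cdot p=0$, has dimension at least $3$ and contains a point $p_n\in\Omega_0$. If the distance from $p_n$ to $\Pi_n\cap\partial\Theta$ is infinite or tends to infinity, take any $2$-plane of $\Pi_n$ through $p_n$. Otherwise, along a subsequence, the first paragraph gives a $2$-plane in $\Pi_n\cap\Theta$ at bounded distance from $p_n$. In both cases a subsequence of these planes converges to a plane $\Pi$, every point of which is a limit of points of $\Pi_n\cap\Theta$.

Let $p\in\Pi$ lie outside the closed horoballs. By local finiteness of the tiling there is $w\in W_I$ such that $wp\in\Omega_0$ and $w\Pi_n$ meets $\Omega_0$ for infinitely many $n$. Since $\Omega_0$ is compact,
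\[
\|w\|=O(|p|),\qquad |v\cdot p|=|wv\cdot wp|=O(|wv|).
\]
By \ref{poly} we can let $p$ tend to an ideal point of $\Pi$ different from $[v]$. Then $|v\cdot p|$ is comparable to $|p|$, so \eqref{expand} holds strictly for $v$ once $p$ is far enough out. For the resulting $w$ it holds for $v_n$ with $n$ large. The remaining inequalities in the definition of admissibility are preserved, because their left sides are $W$-invariant and $|wv_n|\ge|v_n|$. So this $w$ works for infinitely many $n$, a contradiction.
\end{proof}

Let $\cX\to T$ be as in Theorem~\ref{supply}. For small $\eps$ let $T_\eps$ be the open set of points $t$ near which $\cX$ is the pullback of $\cY$ by a map $h$ such that $(h(t),h'(t))$ lies in the interior of the set of $\eps$-admissible pairs.

\begin{lemm}\label{entry}
The complement of $T_\eps$ has measure zero.
\end{lemm}
\begin{proof}
Let $\sigma$ be a local period map. Consider the points $t$ with the following three properties: $\sigma$ is an immersion at $t$; every integral class orthogonal to $\sigma(t)$ is orthogonal to the whole germ of $\sigma$; the real plane of $\sigma(t)$ contains no nonzero rational vector. The first two exclude a countable set. The third excludes a set of measure zero, because the planes containing a given vector form a totally real, real-analytic submanifold of the period domain \cite[\S2.3]{Ver}.

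Fix such a point $t$. If $g\in\Orth(\Lambda)$ moves $\sigma(t)$ into $B$, then near $t$ the family $\cX$ is the pullback of $\cY$ by $g\sigma$. This follows from \ref{k3 facts}(i) and the universality of $\cY$, since the reflections occurring there fix the germ of $\sigma$. So we need only find a suitable $g$.

Let $O\subset B$ be the nonempty open set of $b$ such that the two inequalities in (i) are strict, the real and imaginary parts of $b_L$ are independent, and $b$ is orthogonal to an interior point of $\Omega_0$. Choose $b^*\in O$ of Picard number $20$, and choose $p\in\Omega_0$ orthogonal to it. The stabilizer of $b^*$ in $\Orth(\Lambda)$ contains a lattice of $\Orth(1,19)$. By Borel's density theorem it acts irreducibly on $T_{b^*}B$. Hence it can move any nonzero tangent vector at $b^*$ to one that is not orthogonal to $p$.

By \ref{k3 facts}(ii) there are translates of $\sigma(t)$ converging to $b^*$, and we may assume that the tangent directions converge as well. Composing with an element of the stabilizer, we find a translate $(b,v)$ of $(\sigma(t),\sigma'(t))$ with $b\in O$ and with $v$ not orthogonal to $\Pi=\{p\in\HH: b\cdot p=0\}$.

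Now let $p\in\Pi$ tend to an ideal point not orthogonal to $v$, avoiding the closed horoballs and the mirrors of $W$. This is possible because $\Pi$ lies in no mirror. Choose $w\in W$ with $wp$ in the interior of $\Omega_0$. Then $wb\in O$ and $|wv|\to\infty$, whereas $(wv)^\perp$, $wv\cdot wv$, and $wv\cdot\overline{wv}$ do not change. So eventually $(wb,wv)$ is an interior admissible pair.
\end{proof}

\subsection{Proof of Theorem \ref{supply}}
We take $T^*=T_\eps$, where $\eps$ is small in terms of $\kappa$ and of the data already fixed on $Y$. Constants in $O(\cdot)$ are independent of $\eps$. Those in $O_*(\cdot)$ may depend on $\eps$, on $F$, and on the given compact set. A term is \emph{negligible} if it can be made uniformly smaller than any given constant by choosing first $\eps$ and then $r$ small. With $\nu$ from Lemma~\ref{change}, put
\[
\delta=r^{\kappa/(4\nu)} .
\]
By compactness, finitely many of the maps $h$ in the definition of $T_\eps$ suffice for all $t_*$. Using one of them, we regard $F$ near $t_*$ as a frame of $\cY$ over $h$. This does not change its plugs.

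\subsubsection{Choice of the moves}
Fix a smooth trivialization $\cY\cong B\times Y$ and a metric on $Y$. Fix also a Hermitian metric and a unitary connection on $J$, which we use to compare nearby fibers. Choose $d>0$ so that the preimages of disjoint lines are more than $2d$ apart. For $z\in Y$ let $I(z)$ be the set of lines whose preimage is within distance $d$ of $z$. These lines intersect pairwise.

Let $w$ be a word from Lemma~\ref{rounds} that avoids $I(z)$. It is regular on the product of a fixed neighborhood of $0\in B$ and the ball of radius $d/2$ about $z$. There it is the identity over $b=0$, and its derivatives are uniformly bounded. Over points $b=O(\sqrt\eps)$, therefore, a number $\mu=1+O(\sqrt\eps)$ bounds its fiberwise Lipschitz constant as well as the norms of the induced map on $J$ and of its inverse. We take $\eps$ so small that
\begin{equation}\label{mu}
1\le\mu\le2^{\kappa/(20\nu)} .
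\end{equation}

Start with $(b_0,z_0)=F(t_*,y_*)$ and $v_0=h'(t_*)$. Given $(b_j,z_j)$ and $v_j$, let $w_{j+1}$ be the word provided by Lemma~\ref{rounds} for $(b_j,v_j)$ and $I(z_j)$. Put $(b_{j+1},z_{j+1})=w_{j+1}(b_j,z_j)$ and $v_{j+1}=w_{j+1}v_j$. Write $m_j=w_j\cdots w_1$, and stop at the first $n$ with $|v_n|\ge1/r$. Since the words come from a finite set, $|v_n|=O(1/r)$, and $n\to\infty$ as $r\to0$. By \eqref{expand} and \eqref{mu},
\[
|v_j|\le2^{j-n}|v_n|,\qquad \|m_j\|\le2^{-j}|v_j|^2/|v_0|^2,\qquad
2^n=O_*(1/r),\qquad \mu^n=O_*(\delta^{-1/5}).
\]

\subsubsection{Magnification of the base}
Substitute $t=t_*+\tau/|v_n|$ and put $h_j(\tau)=m_jh(t)\in V$. For $|\tau|\le1$, Taylor's formula for $h$ gives
\begin{equation}\label{base}
h_j(\tau)=b_j+\tau v_j/|v_n|+O_*(2^{j-2n}|\tau|^2).
\end{equation}
For small $r$ it follows that $|h_j(\tau)-b_j|\le2^{j-n+1}|\tau|$. From now on let $|\tau|\le\sqrt\eps$, so that $h_j(\tau)=O(\sqrt\eps)$ for all $j$.

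\subsubsection{Distortion of the fibers}
Let $|y-y_*|<\delta$, and let $d_j$ be the distance from $z_j$ to the $Y$-component of $m_jF(t,y)$. As long as $d_j<d/2$, we have $d_{j+1}\le\mu d_j+O(2^{j-n}|\tau|)$. Hence
\begin{equation}\label{track}
d_j=O(2^{j-n}|\tau|)+O_*\bigl(\mu^n(r+|y-y_*|)\bigr).
\end{equation}
This is negligible. By induction $m_n$ is regular at all these points $F(t,y)$.

Let $M(\tau)$ be the map from $\CC^2\oplus\mathfrak{sl}_2(\CC)$ to $J$ by which $m_nF(t,\cdot)$ pushes forward jets at $y_*$. It is a product $M_n(\tau)\cdots M_0(\tau)$, where $M_0$ comes from $F$ and $M_j$ comes from $w_j$. For small $r$ we have
\begin{equation}\label{M}
\|M(\tau)^{\pm1}\|=O_*(\mu^n)\le\delta^{-1/2}.
\end{equation}
By \eqref{base} and \eqref{track}, $M_j(\tau)-M_j(0)=O(2^{j-n}|\tau|)+O_*(\mu^nr)$ for $j\ge1$. For $j=0$ the difference is $O_*(r)$. Now
\[
M(\tau)M(0)^{-1}-1=\sum_{j=0}^nM_n(\tau)\cdots M_{j+1}(\tau)\bigl(M_j(\tau)-M_j(0)\bigr)M_j(0)^{-1}\cdots M_n(0)^{-1}.
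\]
As $\mu^2<2$, we conclude that
\begin{equation}\label{M variation}
M(\tau)M(0)^{-1}=1+O(|\tau|)+O_*(n\mu^{3n}r).
\end{equation}
Both error terms are negligible.

\subsubsection{Construction of the plugs}
Choose $v\in\mathcal N$ at negligible distance from $v_n/|v_n|$. Let $g$ be any of the elements of $G_0$ that Proposition~\ref{span} uses for $(z_n,v)$. By \eqref{base} the function $(gh_n(\tau))_+$ has a simple zero $\tau_g=O(\eps)$. Its derivative there differs negligibly from $(gv)_+$. Moreover $gh_n(\tau_g)=O(\eps)$, and the first two derivatives of $gh_n$ are $O(1)$ for small $r$.

Choose $k$, the same for all $g$, with $\delta^{3\nu}\le\lambda^{-k}<\lambda\delta^{3\nu}$. Let $F'$ be the product frame over $gm_nh$, and let $t_g$ correspond to $\tau_g$. Apply Proposition~\ref{seed} in the variable $\tau$ and return to $t$. We find that $F'$ has plugs of width $\varrho_0$, at all points of $U_0$, on a disc of radius $O(\delta^{3\nu}r)$ about $t_g$. Their residue fields are
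\[
\frac{\lambda^{-k}}{|v_n|}\Bigl(\frac{a}{(gv)_+}+\text{a term negligible in }C^1\Bigr).
\]

Since $g(z_n)\in U_1$, estimate \eqref{track} lets us write $gm_nF(t,y)=F'(t,\theta(t,y))$ with $\theta$ taking values in $U_0$. By \eqref{M} the hypotheses of Lemma~\ref{change} hold with $t_0=t_g$, $R=\sqrt\eps/(4|v_n|)$, and $e=O_*(\delta^{3\nu})$. We obtain a plug for $gm_nF$, hence by \ref{refl} for $F$. It is a plug at $y_*$ of width $\delta^\nu\ge r^\kappa$, and we enlarge its disc to $\Delta(t_*,r)$. Let $j_g$ be its jet.

By Cauchy's estimates the error in Lemma~\ref{change} contributes $O(\delta^{-2\nu}e^2R)=O_*(\delta^{4\nu}r)$ to $j_g$. Even after multiplication by $M(0)$, this is negligible relative to $\lambda^{-k}/|v_n|$. Together with \eqref{track} and \eqref{M variation} this gives
\[
M(0)\,j_g=\frac{\lambda^{-k}}{|v_n|}\Bigl(\frac{j_{z_n}(g^*a)}{(gv)_+}+\text{a negligible term}\Bigr).
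\]
By Proposition~\ref{span} the convex hull of the vectors in parentheses contains the ball of radius $c_0/2$. By \eqref{M} the convex hull of the jets $j_g$ then contains the ball of radius
\[
\frac{c_0}{2}\,\frac{\delta^{3\nu+1/2}}{|v_n|}.
\]
For small $r$ this exceeds $\delta^{4\nu}r=r^{1+\kappa}$.\qed

\end{document}
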